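\documentclass[11pt,a4paper]{article}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{definition}{Definition}[section]
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{prop}[definition]{Proposition}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{cor}[definition]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[definition]{Remark}
\newtheorem{example}[definition]{Example}
\renewenvironment{proof}{\noindent{\bf Proof.}}{\hspace*{3mm}$\Box$\vspace{9pt}}

\newcommand{\cO}{{\cal O}}
\newcommand{\cD}{{\cal D}}
\newcommand{\cF}{{\cal F}}
\newcommand{\Gm}{{\mathbb G}_m}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\sHom}{{\cal H}om}
\newcommand{\Qcoh}{\operatorname{Qcoh}}

\begin{document}

\title{Strictly atomic sheaves and the resolution property in infinite rank}
\author{Claude}
\date{Autonomous unpublished manuscript}
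\maketitle

\begin{abstract}
The construction of strictly atomic modules in definable categories can be carried out with coherent sheaves, and it then produces vector bundles of countable rank. On a noetherian algebraic stack with affine diagonal, every morphism from a coherent sheaf to a flat sheaf factors through such a bundle.

We deduce that every quasi-coherent sheaf is a quotient of a locally free sheaf, of possibly infinite rank, on every quasi-compact semi-separated scheme. The same holds on every quasi-compact stack with affine diagonal which has finite stabilisers or has characteristic $0$. Also, every $\Gm$-gerbe over a quasi-compact algebraic space with affine diagonal carries a locally free twisted sheaf of countably infinite rank.
\end{abstract}

\tableofcontents

\section{Introduction}

A noetherian scheme or algebraic stack has the resolution property if every coherent sheaf is a quotient of a vector bundle of finite rank. Schemes with an ample family of line bundles have this property, as do separated algebraic surfaces \cite{SchVez}, \cite{Gross}. Totaro \cite{Tot} showed that, for stacks with affine stabilisers, it forces the diagonal to be affine, and he asked whether an affine diagonal suffices when the stabilisers are finite. With stabilisers of positive dimension it does not suffice, as is shown by $\Gm$-gerbes of infinite order \cite{EHKV}.

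Drinfeld \cite{Drin}, building on \cite{RayGru}, proposed that a vector bundle of infinite rank should be a quasi-coherent sheaf whose sections over each affine open form a projective module. The resolution problem makes sense for these bundles: is every quasi-coherent sheaf on a quasi-compact scheme with affine diagonal (a semi-separated scheme) a quotient of one? A positive answer is taken as a hypothesis in, for instance, \cite{EGPT}. What is known without further hypotheses is that such a scheme has a flat generator \cite{AJL}, \cite{Mur}, indeed a very flat one \cite{Pos}, and that the condition on the diagonal is necessary for this \cite{SlaSto}. Those generators are assembled from direct images along open immersions and in general are not locally projective.

There is a parallel problem for the Brauer group. De Jong, Lieblich and Shin \cite{dJLS} asked when a $\Gm$-gerbe has a locally free twisted sheaf of infinite rank. They obtained one over algebraic spaces with the resolution property and over certain pinchings of projective schemes, and they showed that there need not be one in general. To my knowledge both problems have remained open, even for separated schemes of finite type over a field.

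Here we settle both. A quasi-compact stack with affine diagonal has enough bundles of countable rank if it has finite stabilisers, in particular if it is a scheme or algebraic space, or if it has characteristic $0$, \ref{main}. So the infinite-rank form of Totaro's question has a positive answer. Over a quasi-compact algebraic space with affine diagonal, every $\Gm$-gerbe has a locally free twisted sheaf of countably infinite rank, \ref{brauer}.

The method comes from the model theory of modules. Makkai \cite{Makk} showed that a definable category, however few finitely presented objects it has, contains enough objects with a strong finiteness property. Prest \cite{PreSA} calls these strictly atomic. In \cite[\S 4.2]{PreSA} he gives a construction, found with Rothmaler, of such a module as the limit of a sequence of finitely presented modules. The terms of the sequence need not lie in the category. Each step supplies some missing witnesses, and does so freely enough that every morphism into the category extends over the step. We apply this to flat sheaves, among which the finitely presented objects are the vector bundles of finite rank. The new point is that a free step, made on an affine chart, can be imitated by a morphism of coherent sheaves on the whole stack.

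\vspace{4pt}

The paper runs as follows. Section \ref{secatomic} has what we need about strictly atomic modules. The construction is in Section \ref{secsheaves}; it shows, \ref{factor}, that every morphism from a coherent sheaf to a flat sheaf factors through a bundle. For noetherian schemes, this and the known flat generator already solve the resolution problem. Section \ref{secflat} produces flat generators on stacks. Their existence is shown to be local for affine \'etale covers, \ref{etale}, and to follow from finite cohomological dimension, \ref{fincd}. In Section \ref{secmain} we remove the noetherian hypothesis and draw the conclusions, ending with the case which our arguments leave open. Section \ref{secbg} lists the standard results that are used.

\section{Background}

Rings are commutative. Throughout, $X$ is a quasi-compact algebraic stack with affine diagonal, and we fix a smooth surjection $\pi:\Spec A\to X$. Since the diagonal is affine, so is $\pi$. A reader interested only in schemes may take $\Spec A$ to be the disjoint union of the members of a finite affine open cover.

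``Sheaf'' always means quasi-coherent sheaf, and $\Hom$ and $\Ext$ of sheaves are taken in the Grothendieck category $\Qcoh(X)$. We identify sheaves on $\Spec A$ with $A$-modules. A sheaf $F$ is {\bf flat}, or {\bf countably generated}, if the module $\pi^\ast F$ is so. By a {\bf bundle} we mean a sheaf $V$ such that $\pi^\ast V$ is countably generated and projective. We say that $X$ has {\bf enough bundles} if every sheaf is a quotient of a direct sum of bundles, and that it has {\bf enough flats} if every sheaf is a quotient of a flat sheaf. None of these notions depends on $\pi$; see Section \ref{secbg}.

Only the first properties of pp formulas are needed, and \cite[\S\S 1.1, 1.2]{PreNBK} covers them.

\section{Strictly atomic flat modules}\label{secatomic}

In this section $A$ is noetherian. The class $\cF$ of flat $A$-modules is then a definable category, that is, it is closed under products, direct limits and pure submodules.

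\begin{definition} (\cite[\S 4]{PreSA}) Let $\cD$ be a definable category of modules. A module $M\in\cD$ is {\bf strictly $\cD$-atomic} if each finite tuple $\overline{a}$ from $M$ satisfies a pp formula $\phi$ with the following property: whenever $D\in\cD$ and $\overline{b}\in\phi(D)$, some morphism $M\to D$ takes $\overline{a}$ to $\overline{b}$.
\end{definition}

The next lemma isolates the part of the argument of \cite[\S 4.2]{PreSA} that we use.

\begin{lemma}\label{chain} Let $M_0\xrightarrow{f_0}M_1\xrightarrow{f_1}\cdots$ be a sequence of finitely presented modules whose direct limit $M$ is in $\cD$. Suppose that, for each $m$, every morphism from $M_m$ to a module in $\cD$ factors through $f_m$. Then every such morphism extends to $M$, and $M$ is strictly $\cD$-atomic.
\end{lemma}
\begin{proof} Extending one step at a time gives a compatible family of morphisms, hence a morphism from $M$.

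A tuple $\overline{a}$ from $M$ is the image of a tuple $\overline{c}$ from some $M_m$. Since $M_m$ is finitely presented, there is a pp formula $\phi$ such that, for each module $D$, the set $\phi(D)$ consists of the images of $\overline{c}$ under the morphisms $M_m\to D$ (\cite[1.2.6, 1.2.7]{PreNBK}). In particular $\overline{a}\in\phi(M)$. If $D\in\cD$ and $\overline{b}\in\phi(D)$, take a morphism $M_m\to D$ with $\overline{c}\mapsto\overline{b}$ and extend it to $M$.
\end{proof}

The following is a case of the theorem of Raynaud and Gruson \cite{RayGru} that countably generated flat Mittag-Leffler modules are projective. For its extension to definable categories, due to Rothmaler, see \cite[\S 3]{PreSA}. The proof is short enough to include.

\begin{lemma}\label{proj} A countably generated strictly $\cF$-atomic module $M$ is projective.
\end{lemma}
\begin{proof} Let $x\in M$ and let $\phi$ be as in the definition. An epimorphism $F\to M$ with $F$ free is pure, because $M$ is flat. So $x$ has a preimage $y\in\phi(F)$, and there is a morphism $M\to F$ with $x\mapsto y$. Compose this with the projection to a finitely generated free summand of $F$ containing $y$, and then with $F\to M$. We obtain an endomorphism of $M$ which fixes $x$ and factors through a finitely generated free module.

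Let $x_0,x_1,\dots$ generate $M$. Set $e_0=1_M$. Given $e_m$, choose $\alpha_m:M\to P_m$ and $\beta_m:P_m\to M$, with $P_m$ free, such that $\beta_m\alpha_m$ fixes $e_m(x_m)$, and set $e_{m+1}=(1-\beta_m\alpha_m)e_m$. Then $e_m(x_i)=0$ for $m>i$. So the maps $\alpha_me_m$ define a morphism $M\to\bigoplus_mP_m$. Its composition with $(\beta_m)_m$ is $\sum_m(e_m-e_{m+1})=1_M$.
\end{proof}

We also need the standard flat preenvelope of a finitely presented module.

\begin{lemma}\label{preenv} For each finitely generated module $M$ there is a morphism $a:M\to P$, with $P$ finitely generated and free, through which every morphism from $M$ to a flat module factors.
\end{lemma}
\begin{proof} Let the components of $a:M\to A^n$ be generators of the module $\Hom_A(M,A)$. Every morphism from $M$ to a finitely generated free module factors through $a$. By Lazard's theorem, every morphism from $M$ to a flat module factors through a finitely generated free module.
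\end{proof}

\section{Strictly atomic sheaves}\label{secsheaves}

{\bf In this section and the next, $X$ is noetherian.} Call a morphism $f$ between coherent sheaves {\bf null} if $\pi^\ast f$ factors through a finitely generated free module. The direct limit of a sequence of null morphisms is flat, because its inverse image is a direct limit of free modules.

The morphism $a$ of \ref{preenv} lives on the chart and has no reason to descend to $X$. But we can find a morphism of sheaves whose inverse image both factors through $a$ and has $a$ as a factor.

\begin{prop}\label{step} Let $g:E\to G$ be a morphism from a coherent sheaf to a flat sheaf. Then $g$ has a factorisation $E\xrightarrow{f}E'\to G$, with $E'$ coherent, such that:

\noindent (1) $f$ is null;

\noindent (2) every morphism from $\pi^\ast E$ to a flat module factors through $\pi^\ast f$.
\end{prop}
\begin{proof} Take $a:\pi^\ast E\to P$ as in \ref{preenv} and let $a^\sharp:E\to\pi_\ast P$ be its adjoint. Consider
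$$h=(g,a^\sharp):E\longrightarrow H=G\oplus\pi_\ast P.$$
Since $\pi$ is affine and flat, $\pi_\ast P$ is flat, and hence so is $H$. Therefore $\pi^\ast h=ba$ for some $b:P\to\pi^\ast H$. The sheaf $H$ is the directed union of its coherent subsheaves and $P$ is finitely generated. So there is a coherent $E'\subseteq H$ with $b(P)\subseteq\pi^\ast E'$.

The composition $E\to H\to H/E'$ becomes zero after applying the faithful functor $\pi^\ast$. Thus $h$ restricts to a morphism $f:E\to E'$. Its composition with the projection to $G$ is $g$. Also $\pi^\ast f=ba$, which proves (1).

Let $r:\pi^\ast E'\to P$ be adjoint to the other projection $E'\to\pi_\ast P$. Then $r\circ\pi^\ast f$ is adjoint to $a^\sharp$, so it equals $a$. Every morphism from $\pi^\ast E$ to a flat module factors through $a$, hence through $\pi^\ast f$.
\end{proof}

\begin{theorem}\label{factor} Let $X$ be a noetherian algebraic stack with affine diagonal. Every morphism $E\to G$ from a coherent sheaf to a flat sheaf factors as $E\to V\to G$, where $V$ is a bundle. We may arrange that every morphism from $\pi^\ast E$ to a flat module extends to $\pi^\ast V$.
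\end{theorem}
\begin{proof} Starting with $E_0=E$, apply \ref{step} repeatedly. We obtain a sequence $E_0\to E_1\to\cdots$ of coherent sheaves, with compatible morphisms to $G$, in which every step satisfies (1) and (2). Let $V$ be its direct limit, so that $E\to G$ factors through $V$.

The module $\pi^\ast V=\varinjlim\pi^\ast E_m$ is countably generated, and it is flat by (1). By (2) and \ref{chain} it is strictly $\cF$-atomic and has the stated extension property. By \ref{proj} it is projective.
\end{proof}

\begin{example} The summand $\pi_\ast P$ in \ref{step} is essential. Take $X=\Spec{\mathbb Z}$ and $G={\mathbb Q}$. The inclusions ${\mathbb Z}\subseteq\frac{1}{2!}{\mathbb Z}\subseteq\frac{1}{3!}{\mathbb Z}\subseteq\cdots$ are null, but the limit is ${\mathbb Q}$. Condition (2) is what stops an element from acquiring new divisibility properties at every stage. The sheaves $E_m$ which achieve this need not embed in $G$.
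\end{example}

\begin{cor}\label{flatsbundles} If $X$ is noetherian and has enough flats, then it has enough bundles.
\end{cor}
\begin{proof} A flat sheaf $G$ is the union of its coherent subsheaves, and each of the inclusions factors through a bundle. The direct sum of these bundles maps onto $G$.
\end{proof}

\section{Flat generators}\label{secflat}

For schemes, the existence of enough flats is in \cite{AJL} and \cite{Mur}. To reach stacks we resolve a sheaf to the right by direct images, resolve each term to the left by flat sheaves, and totalise. Two elementary observations come first.

\begin{lemma}\label{transfer} Let $q:W\to X$ be an affine morphism.

\noindent (a) If $X$ has enough flats, or enough bundles, then so has $W$. This part does not need $X$ to be noetherian.

\noindent (b) If $q$ is finite, flat and surjective, and $W$ has enough flats, then so has $X$.
\end{lemma}
\begin{proof} (a) For every sheaf $F$ on $W$ the counit $q^\ast q_\ast F\to F$ is onto. The functor $q^\ast$ preserves epimorphisms, direct sums, flat sheaves and bundles.

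(b) The sheaf $q_\ast\cO_W$ is locally free of finite rank and $\cO_X\to q_\ast\cO_W$ is locally split. So, for a sheaf $F$ on $X$, evaluation at $1$ is an epimorphism $\sHom(q_\ast\cO_W,F)\to F$. Its domain is a $q_\ast\cO_W$-module, so has the form $q_\ast F'$. Now $F'$ is a quotient of a flat sheaf, and $q_\ast$ is exact and preserves flatness.
\end{proof}

Say that a sheaf on $X$ is {\bf induced} if it has the form $p_\ast M$, where $p:W\to X$ is affine and flat, $W$ has enough flats, and $M$ is any sheaf on $W$. For instance $\pi_\ast M$ is induced for every $A$-module $M$. By the projection formula, the tensor product of an induced sheaf with any sheaf is induced.

A {\bf flat complex} will be a cochain complex of flat sheaves which is zero in positive degrees. A sheaf is regarded as a complex in degree $0$.

\begin{lemma}\label{column} Let $T$ be an induced sheaf and let $K\to T$ be a chain map from a flat complex. It factors as $K\to Q\to T$, where $Q$ is a flat complex, $Q\to T$ is a quasi-isomorphism and $K\to Q$ is a split monomorphism in each degree.
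\end{lemma}
\begin{proof} Write $T=p_\ast M$ and consider the adjoint map $p^\ast K\to M$. We enlarge $p^\ast K$ to a flat resolution $F$ of $M$. Set $F^0=p^\ast K^0\oplus G^0$, where $G^0$ is flat and maps onto $M$. For $j<0$ set $F^j=p^\ast K^j\oplus G^j$, where $G^j$ is flat and maps onto the kernel of the map, already defined, with domain $F^{j+1}$.

Since $p_\ast$ is exact and preserves flatness, $p_\ast F$ is a flat complex and $p_\ast F\to T$ is a quasi-isomorphism through which $K\to T$ factors. Let $Q$ be the direct sum of $p_\ast F$ and the cone of the identity of $K$. This cone is an acyclic flat complex. Map it to $T$ by zero, and map $K$ to it by the canonical inclusion, which is split in each degree.
\end{proof}

\begin{prop}\label{total} Suppose that $0\to F\to T^0\to\cdots\to T^n$ is an exact sequence of sheaves with every $T^i$ induced. Then $F$ is a quotient of a flat sheaf in each of the following cases:

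\noindent (a) the last map of the sequence is onto;

\noindent (b) $A$ has global dimension at most $n$.
\end{prop}
\begin{proof} We construct flat complexes $Q_0,\dots,Q_n$, quasi-isomorphisms $Q_i\to T^i$, and chain maps $d:Q_{i-1}\to Q_i$ lying over $T^{i-1}\to T^i$. These will satisfy $d^2=0$, and each $K_i=Q_i/dQ_{i-1}$ will be a flat complex. Start with $Q_{-1}=K_{-1}=0$.

Suppose that $Q_{i-1}$ has been constructed. The composition $Q_{i-1}\to T^{i-1}\to T^i$ factors through $K_{i-1}$. Apply \ref{column} to $K_{i-1}\to T^i$ to get $Q_i$, and let $d$ be the composition $Q_{i-1}\to K_{i-1}\to Q_i$. The terms of $K_i$ are direct summands of those of $Q_i$, so they are flat.

Let $L$ be the total complex of $Q_0\to\cdots\to Q_n$. There are only finitely many columns, so $L$ is quasi-isomorphic to $T^0\to\cdots\to T^n$. Its terms are flat and are zero in degrees greater than $n$. The sheaf $Z$ of cycles of $L$ in degree $0$ maps onto $H^0(L)=F$. If $n=0$ then $Z=L^0$ is flat. Otherwise there is an exact sequence
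$$0\to Z\to L^0\to\cdots\to L^n\to H^n(L)\to0.$$
In case (a) we have $H^n(L)=0$, and in case (b) the flat dimension of $\pi^\ast H^n(L)$ is at most $n$. Either way $Z$ is flat.
\end{proof}

\begin{cor}\label{regular} If $A$ has finite global dimension, then $X$ has enough flats.
\end{cor}
\begin{proof} Every sheaf $F$ embeds in the induced sheaf $\pi_\ast\pi^\ast F$. Repeating this with the cokernels gives a sequence as in \ref{total} of any length we wish.
\end{proof}

\subsection{\'Etale covers}

We use the alternating \v{C}ech complex of an \'etale cover. The same device is used in \cite{Stacks} to bound the cohomological dimension of algebraic spaces.

\begin{prop}\label{etale} Let $p:W\to X$ be affine, \'etale and surjective. If $W$ has enough flats, then so has $X$.
\end{prop}
\begin{proof} Let $W^{[n]}$ be the complement of all the diagonals in the $(n+1)$-fold fibre product of $W$ over $X$. It is open and closed in that product, since $p$ is \'etale and separated. So it is affine over $W$ and has enough flats, by \ref{transfer}(a). It is empty for large $n$, because the geometric fibres of $p$ have bounded size.

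The symmetric group $S_{n+1}$ acts freely on $W^{[n]}$ over $X$. The quotient $p_n:W_n\to X$ is affine and \'etale, and $W^{[n]}\to W_n$ is an $S_{n+1}$-torsor. So $W_n$ has enough flats, by \ref{transfer}(b).

Let $J^n$ be the sheaf of alternating \v{C}ech $n$-cochains of $p$ with values in $\cO_X$. Its sections are the functions on the $(n+1)$-fold product which vanish on the diagonals and transform by the sign character. Then $J^n=p_{n\ast}L_n$, where $L_n$ is the line bundle on $W_n$ associated with the sign character. Thus $J^n$ is induced, and is zero for large $n$. The \v{C}ech differential gives a finite complex
$$0\to\cO_X\to J^0\to J^1\to\cdots\to J^r\to0.$$
After base change along $p$, the cover has a section $s$. The usual homotopy $c\mapsto c(s,-,\dots,-)$ preserves alternating cochains, so it contracts the complex. Hence the complex is exact and remains so when tensored with any sheaf $F$. Now apply \ref{total}(a).
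\end{proof}

\begin{cor}\label{quasifinite} If the diagonal of $X$ is quasi-finite, then $X$ has enough flats.
\end{cor}
\begin{proof} If $X$ is Deligne--Mumford, in particular if it is a scheme or an algebraic space, we can take $W$ in \ref{etale} to be an affine scheme.

In general there are an affine \'etale surjection $W\to X$ and a finite flat surjection from an affine scheme to $W$ (Section \ref{secbg}). Then $W$ has enough flats by \ref{transfer}(b), and \ref{etale} applies.
\end{proof}

\subsection{Finite cohomological dimension}

In this subsection we suppose that there is an integer $d\geq0$ such that $H^i(X,F)=0$ for all $i>d$ and all sheaves $F$. Our aim is again a finite resolution of $\cO_X$ by induced sheaves. The argument is related to the proof in \cite{Mat} that countably presented faithfully flat algebras are descendable.

\begin{lemma}\label{extvan} If $G$ is a countably generated flat sheaf, then $\Ext^i(G,N)=0$ for every sheaf $N$ and every $i\geq d+2$.
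\end{lemma}
\begin{proof} Choose a resolution $N\to I^\bullet$ by sheaves $\pi_\ast I$ with $I$ an injective module. These are injective sheaves. If $E$ is coherent then $\sHom(E,\pi_\ast I)\simeq\pi_\ast\Hom_A(\pi^\ast E,I)$, which has no higher cohomology. So, writing ${\cal H}^q(E)$ for the $q$th cohomology sheaf of $\sHom(E,I^\bullet)$, we have a spectral sequence
$$H^p(X,{\cal H}^q(E))\Longrightarrow\Ext^{p+q}(E,N),$$
natural in $E$.

We have $\pi^\ast{\cal H}^q(E)=H^q\Hom_A(\pi^\ast E,\pi^\ast I^\bullet)$. If $P$ is free of finite rank and $q>0$, then $H^q\Hom_A(P,\pi^\ast I^\bullet)=0$. Hence a null morphism induces zero on ${\cal H}^q$ for $q>0$. In total degree $j>d$, only the terms with $0\leq p\leq d$ can be nonzero, and all of these have $q>0$. Therefore a composition of $d+1$ null morphisms induces zero on $\Ext^j(-,N)$ for every $j>d$.

If $E\subseteq G$ is coherent, then $\pi^\ast E\to\pi^\ast G$ factors through a finitely generated free module. So $E$ is contained in a coherent $E'\subseteq G$ with $E\to E'$ null. Since $G$ is countably generated, it is the union of a chain $E_0\subseteq E_1\subseteq\cdots$ of coherent subsheaves with null inclusions. Consider the exact sequence
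$$0\to\bigoplus_mE_m\xrightarrow{\,1-\sigma\,}\bigoplus_mE_m\to G\to0,$$
where $\sigma$ is the shift. For $j>d$, the endomorphism induced by $\sigma$ on $\prod_m\Ext^j(E_m,N)$ is nilpotent, so $1-\sigma$ induces an automorphism. The long exact sequence now gives $\Ext^i(G,N)=0$ whenever $i-1>d$.
\end{proof}

Write ${\cal C}$ for the class of sheaves which have a well-ordered continuous filtration with countably generated flat factors, and ${\cal C}_A$ for the corresponding class of $A$-modules. These classes consist of flat objects and are closed under extensions. We have $\pi^\ast{\cal C}\subseteq{\cal C}_A$ and $\pi_\ast{\cal C}_A\subseteq{\cal C}$, because both functors are exact, commute with direct limits and preserve countably generated flat objects.

\begin{lemma}\label{embed} For each $Z\in{\cal C}$ there is an exact sequence $0\to Z\to J\to Z'\to0$ with $Z'\in{\cal C}$, with $J=\pi_\ast M$ for a flat module $M$, and with $\Ext^j(G,J)=0$ for all $G\in{\cal C}$ and $j\geq1$.
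\end{lemma}
\begin{proof} By the Eklof--Trlifaj theorem, $\pi^\ast Z$ embeds in a module $M$ such that $M/\pi^\ast Z\in{\cal C}_A$ and $\Ext^1_A(F,M)=0$ for every countably generated flat module $F$. The module $M$ is flat. Such modules $F$ have projective dimension at most $1$. So Eklof's lemma gives $\Ext^j_A(F,M)=0$ for all $F\in{\cal C}_A$ and $j\geq1$. Set $J=\pi_\ast M$. For $G\in{\cal C}$ and $j\geq1$ we then have $\Ext^j(G,J)\simeq\Ext^j_A(\pi^\ast G,M)=0$.

Embed $Z$ in $J$ by $Z\to\pi_\ast\pi^\ast Z\to\pi_\ast M$. The cokernel of the first map is $C\otimes Z$, where $C=\pi_\ast A/\cO_X$. Since $C$ is countably generated and flat, $C\otimes Z\in{\cal C}$. The cokernel of the second map is $\pi_\ast(M/\pi^\ast Z)$, which also is in ${\cal C}$. Hence $Z'=J/Z\in{\cal C}$.
\end{proof}

\begin{prop}\label{fincd} If $X$ has finite cohomological dimension, then it has enough flats.
\end{prop}
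\begin{proof} Starting from $Z^0=\cO_X$, use \ref{embed} to obtain exact sequences $0\to Z^i\to J^i\to Z^{i+1}\to0$. Put $n=d+2$. Dimension shifting gives
$$\Ext^1(Z^n,Z^{n-1})\simeq\Ext^n(Z^n,\cO_X).$$
The right-hand side is zero, by \ref{extvan} and Eklof's lemma. Therefore $Z^{n-1}$ is a direct summand of $J^{n-1}$.

Let $S$ be the direct sum of countably infinitely many copies of $J^{n-1}$. Then $Z^{n-1}\oplus S\simeq S$, by Eilenberg's swindle. So we have an exact sequence
$$0\to\cO_X\to J^0\to\cdots\to J^{n-3}\to J^{n-2}\oplus S\to Z^{n-1}\oplus S\to0$$
in which each term after $\cO_X$ is $\pi_\ast$ of a flat module. A bounded exact complex of flat sheaves remains exact when tensored with any sheaf $F$. Now apply \ref{total}(a).
\end{proof}

\section{Enough bundles}\label{secmain}

From now on $X$ need not be noetherian.

\begin{theorem}\label{main} Let $X$ be a quasi-compact algebraic stack with affine diagonal. Suppose that one of the following holds:

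\noindent (1) the diagonal of $X$ is quasi-finite, as it is for schemes, algebraic spaces and Deligne--Mumford stacks;

\noindent (2) $X$ is defined over ${\mathbb Q}$;

\noindent (3) $X$ is noetherian and has finite cohomological dimension;

\noindent (4) $X$ is smooth over a regular noetherian ring of finite Krull dimension.

\noindent Then $X$ has enough bundles. More precisely, every sheaf on $X$ is a quotient of a direct sum of sheaves whose inverse image on every affine scheme over $X$ is free of countably infinite rank. For a sheaf of finite type, one summand suffices.
\end{theorem}
\begin{proof} In case (3), $X$ has enough flats by \ref{fincd}. In case (4) it is noetherian and $A$ has finite global dimension, so it has enough flats by \ref{regular}. In both cases it has enough bundles, by \ref{flatsbundles}.

For the other cases we use noetherian approximation (Section \ref{secbg}). In case (1) there is an affine morphism $X\to X_0$, where $X_0$ is of finite type over ${\mathbb Z}$ with affine, quasi-finite diagonal. By \ref{quasifinite} and \ref{flatsbundles}, $X_0$ has enough bundles. In case (2) there is an affine morphism $X\to X_0$, where $X_0$ is of finite type over ${\mathbb Q}$ with affine diagonal. Such a stack has finite cohomological dimension, so it has enough bundles by case (3). In either case $X$ has enough bundles, by \ref{transfer}(a).

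A sheaf of finite type which is a quotient of a direct sum of bundles is a quotient of a finite subsum, and this is a bundle. Finally, a bundle $V$ is a quotient of $V\oplus\cO_X^{(\omega)}$. On an affine scheme the latter is the sum of a countably generated projective module and a free module of countably infinite rank. So it is free, by Eilenberg's swindle.
\end{proof}

For schemes the condition on the diagonal is exactly the right one.

\begin{cor}\label{schemes} For a quasi-compact, quasi-separated scheme the following are equivalent:

\noindent (i) its diagonal is affine;

\noindent (ii) every quasi-coherent sheaf is a quotient of a locally free sheaf;

\noindent (iii) every quasi-coherent sheaf is a quotient of a locally projective sheaf.
\end{cor}
\begin{proof} (i)$\Rightarrow$(ii) is by \ref{main}(1), and (ii)$\Rightarrow$(iii) is clear. If (iii) holds then there is a flat generator. By the main theorem of \cite{SlaSto}, a quasi-compact, quasi-separated scheme with a flat generator has affine diagonal.
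\end{proof}

In particular, the hypothesis of enough infinite-dimensional vector bundles, under which a model structure is constructed in \cite{EGPT}, holds for every quasi-compact semi-separated scheme.

The next corollary may be compared with Thomason's results \cite{Tho} for representations of finite rank, where either the group is restricted or the base is regular of dimension at most $2$.

\begin{cor} Let $R$ be a ${\mathbb Q}$-algebra, or a regular noetherian ring of finite Krull dimension. Let $G$ be a flat affine group scheme of finite presentation over $R$. Then every representation of $G$ is a quotient of one which is free as an $R$-module.
\end{cor}
\begin{proof} The classifying stack $BG$ is quasi-compact, has affine diagonal and is smooth over $R$. Its sheaves are the representations of $G$, and inverse image along $\Spec R\to BG$ gives the underlying module. Apply \ref{main}(2) or (4).
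\end{proof}

\subsection{Twisted sheaves}

For gerbes a suitable flat sheaf is at hand, so we need only \ref{factor}.

\begin{theorem}\label{brauer} Let $S$ be a quasi-compact algebraic space with affine diagonal and let $\alpha\in H^2_{\text{\rm\'et}}(S,\Gm)$. Then there is an $\alpha$-twisted sheaf which is, \'etale-locally on $S$, free of countably infinite rank.
\end{theorem}
\begin{proof} By noetherian approximation, $\alpha$ is the inverse image of a class on a noetherian algebraic space with affine diagonal. So we may suppose that $S$ is noetherian. The gerbe $X\to S$ with class $\alpha$ is then a noetherian stack with affine diagonal.

Choose an \'etale surjection $\Spec A\to S$ over which $X$ has a section. The projection
$$p:W=X\times_S\Spec A\simeq B\Gm\times\Spec A\longrightarrow X$$
is affine and \'etale, and we take $\pi$ to be the composition $\Spec A\to W\to X$. Let $L$ be the tautological line bundle of weight $1$ on $W$. Then $p_\ast L$ is flat and of weight $1$, and the counit $p^\ast p_\ast L\to L$ is onto. So there is a coherent $E\subseteq p_\ast L$ such that $p^\ast E\to L$ is onto.

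By \ref{factor}, the inclusion of $E$ factors as $E\to V\to p_\ast L$ with $V$ a bundle. Both $E$ and $p_\ast L$ have weight $1$, so we may replace $V$ by its summand of weight $1$. Now $p^\ast V\to L$ is onto. Hence $\pi^\ast V\simeq A\oplus N$ for a countably generated projective module $N$. The sheaf $V^{(\omega)}$ has weight $1$, and $\pi^\ast V^{(\omega)}\simeq A^{(\omega)}\oplus N^{(\omega)}\simeq A^{(\omega)}$.
\end{proof}

\begin{example} Infinite rank cannot be avoided in \ref{factor}, \ref{main} or \ref{brauer}. There are connected normal complex surfaces with a class $\alpha$ of infinite order in $H^2_{\text{\rm\'et}}(S,\Gm)$; see \cite{EHKV}. The determinant of a twisted vector bundle of rank $r>0$ would show that $r\alpha=0$. So on the corresponding gerbe every vector bundle of finite rank has zero summand of weight $1$.
\end{example}

We have not proved that every stack with affine diagonal has enough bundles. Theorem \ref{main} does not cover all singular stacks which have stabilisers of positive dimension in positive characteristic. By \ref{flatsbundles} and noetherian approximation, what remains is the following.

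\vspace{4pt}

\noindent{\bf Question:} Does every algebraic stack of finite type over ${\mathbb Z}$ with affine diagonal have enough flats?

\section{Background from algebraic geometry and homological algebra}\label{secbg}

We list the results which have been used without proof. General references for stacks are \cite{LMB} and \cite{Stacks}.

\paragraph{Affine morphisms}
If $p:W\to X$ is affine, then $p_\ast$ is exact and commutes with direct limits. The counit $p^\ast p_\ast M\to M$ is onto, and $F\otimes p_\ast M\simeq p_\ast(p^\ast F\otimes M)$. If $p$ is also flat, then $p_\ast$ preserves flatness, as one sees by base change to an affine scheme.

\paragraph{The chart}
The functor $\pi^\ast$ is exact and faithful. We have $\pi^\ast\pi_\ast M\simeq\Gamma\otimes_AM$, where $\Spec\Gamma=\Spec A\times_X\Spec A$ and the two $A$-algebra structures on $\Gamma$ are both smooth. Thus $\pi_\ast$ preserves countable generation. The unit $F\to\pi_\ast\pi^\ast F$ becomes a split monomorphism after applying $\pi^\ast$. In particular $\pi_\ast A/\cO_X$ is flat.

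Since $\pi^\ast$ and $\pi_\ast$ are exact adjoint functors, $\Ext^j(G,\pi_\ast M)\simeq\Ext^j_A(\pi^\ast G,M)$. Every sheaf embeds in an injective sheaf of the form $\pi_\ast I$. The sheaves $\pi_\ast M$ have no higher cohomology, so $H^i(X,F)\simeq\Ext^i(\cO_X,F)$.

\paragraph{Coherent subsheaves}
On a noetherian stack every sheaf is the directed union of its coherent subsheaves \cite[15.4]{LMB}. If $E$ is coherent, then $\sHom(E,N)$ is quasi-coherent and its formation commutes with $\pi^\ast$.

\paragraph{Descent}
Flatness, countable generation and projectivity of modules descend along faithfully flat ring homomorphisms. For projectivity this is from \cite{RayGru}; see also \cite[Tag 05A9]{Stacks}. Hence the inverse image of a bundle on any affine scheme over $X$ is countably generated and projective.

\paragraph{Stacks with quasi-finite diagonal}
Suppose that $X$ is quasi-compact with quasi-finite, separated diagonal. By \cite[Thm.~7.2]{RydDev} there are a representable \'etale surjection $W\to X$, with $W$ quasi-compact, and a finite locally free surjection $Z\to W$ with $Z$ a quasi-affine scheme.

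Each orbit of the groupoid $Z\times_WZ\rightrightarrows Z$ is finite, so lies in an affine open, hence in an invariant affine open \cite[Exp.~V]{SGA3}. Replacing $W$ by a finite disjoint union of open substacks, we may take $Z$ to be affine. If the diagonal of $X$ is affine, then $Z\to X$ is affine. So is $W\to X$, because the quotient of an affine scheme by a finite locally free equivalence relation is affine \cite[Exp.~V, 4.1]{SGA3}.

\paragraph{Noetherian approximation}
A quasi-compact stack $X$ with affine diagonal is the limit of an inverse system, with affine transition maps, of stacks $X_\lambda$ of finite type over ${\mathbb Z}$ with affine diagonal. If $X$ has quasi-finite diagonal, or is an algebraic space, the $X_\lambda$ may be chosen with the same property. See \cite{RydApp} for these two cases and for the descent of properties of the diagonal, and \cite{RydAbs} for the general case. If $X$ is defined over ${\mathbb Q}$, then the morphisms $X\to X_\lambda\times\Spec{\mathbb Q}$ are affine. For algebraic spaces, $H^2_{\text{\rm\'et}}(X,\Gm)=\varinjlim H^2_{\text{\rm\'et}}(X_\lambda,\Gm)$ \cite{Stacks}.

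\paragraph{Cohomological dimension}
A stack of finite type over a field of characteristic $0$ with affine diagonal has finite cohomological dimension for quasi-coherent sheaves \cite[Thm.~1.4.2]{DriGai}; see also \cite{HalRyd}.

\paragraph{Gerbes}
A sheaf on a $\Gm$-gerbe is the direct sum of its weight subsheaves, and morphisms respect weights. The twisted sheaves are those of weight $1$ \cite{Lie}.

\paragraph{Filtrations}
Eklof's lemma states that, in a Grothendieck category, if $G$ has a well-ordered continuous filtration whose factors $F$ satisfy $\Ext^1(F,N)=0$, then $\Ext^1(G,N)=0$ (\cite[6.2]{GT} for modules, \cite[6.2]{Hov} in general). Applied to the cosyzygies of $N$, it gives the same for each $\Ext^j$ with $j\geq1$.

The Eklof--Trlifaj theorem \cite[6.11]{GT} states that, given a set ${\cal S}$ of modules, every module $N$ embeds in a module $M$ such that $\Ext^1({\cal S},M)=0$ and $M/N$ has such a filtration with factors in ${\cal S}$.

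A countably presented flat module is the limit of a sequence of finitely generated free modules, so it has projective dimension at most $1$.

\end{document}
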